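\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{algo}{Algorithm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\hl}{\hat\lambda}
\newcommand{\hh}{\hat h}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\PGL}{PGL}
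\DeclareMathOperator{\Frac}{Frac}

\title{Birational equivalence of algebraic surfaces is decidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give an algorithm that decides whether two surfaces over the algebraic
numbers are birational. It also applies to $n$-dimensional varieties of
Kodaira dimension at least $n-2$ whose Iitaka fibre is not an abelian
surface. A pluricanonical map reduces the problem to listing the
polarizations of its generic fibre. For elliptic fibres this requires
Mordell--Weil groups over function fields. We show that these can be
computed, by proving the $2$-adic Tate conjecture for elliptic surfaces
over number fields.
\\[2mm]
{\bf MSC2020:} 14E05, 14Q10, 14J27, 14C22
\end{abstract}

\tableofcontents

\section{Introduction}

Let two algebraic surfaces be given by equations with coefficients in
$\Qb$. We show that one can decide whether they are birational. In other
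words, we solve the following problem in dimension two:
\begin{center}
\it For given varieties $X$ and $Y$ over $\Qb$, decide whether there is a
birational map $X\dashrightarrow Y$.
\end{center}
In dimension $n\geq3$ we solve it if $\kappa(X)\geq n-1$, and also if
$\kappa(X)=n-2$ and the Iitaka fibre is not birational to an abelian
surface. The procedure is Algorithm~\ref{alg}, and
Theorem~\ref{thm:main} asserts its correctness. It depends on no
conjecture. We obtain no bound on its running time.

The problem has been solved for curves and for varieties of general type;
see \cite[Lemma~5.1]{bggp} and the argument of Totaro in
\cite[Remark~12.3]{poonen}. Truong \cite{truong} decides the existence of
a birational map of prescribed degree and proposes to attack the general
problem through the Iitaka fibration. Yasuda \cite{yasuda} decides
isomorphism for K3 surfaces with finite automorphism group, by computing
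their nef cones. These works leave open the other K3 surfaces, as well as
Enriques, abelian and properly elliptic surfaces.

The elliptic case is the hard one. A surface of Kodaira dimension one is
birational to its Jacobian surface exactly when its elliptic fibration
has a section. So we must be able to certify that there is no section of
any degree. Poonen, Testa and van Luijk \cite{ptl} have an algorithm for
Picard numbers, which terminates if the Tate conjecture holds for the
input. Theorem~\ref{thm:tate} shows that it terminates on elliptic
surfaces.

As in the work of Artin and Swinnerton-Dyer \cite{asd}, the proof of
Theorem~\ref{thm:tate} starts from the torsors of unbounded order that a
counterexample would provide. A box principle gives one of them an
integral formal section that agrees to high order with an analytic
section of bounded size. We then count auxiliary functions, in the manner
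of the algebraicity criteria of Andr\'e and Bost \cite{andreG,bost,bc}.
The necessary zero estimate sums local heights over pairs of points, a
device used by Hindry and Silverman \cite{hs}.

In Section~\ref{sec:maps} we decide birational equivalence from a finite
list of polarizations of the generic fibre. Section~\ref{sec:base} names
the five kinds of fibres that occur and states the two theorems. We
compute the lists in Section~\ref{sec:pol} and draw some consequences in
Section~\ref{sec:app}. The theorems are proved in
Section~\ref{sec:proofs}.

\section{Basic notions and known results}
\label{sec:pre}

Varieties are geometrically integral. A \emph{function field} is a
finitely generated extension of $\Qb$, possibly $\Qb$ itself. Over such
fields we freely use the standard algorithms for factorization,
elimination, resolution of singularities, coherent cohomology and
intersection numbers. We also use quantifier elimination over $\Qb$.
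Points, curves and rational maps can be enumerated, so an object with a
testable property can be found by search once it is known to exist.

We write $N^1(S)$ for the group of divisors on a smooth projective
surface $S$ modulo numerical equivalence, and $\rho(S)$ for the geometric
Picard number.

\begin{definition}
A smooth projective surface $S$ over a number field $K$ has the
\emph{Tate property} if every class in $H^2(S_{\bar K},\Q_2(1))$ that is
fixed by an open subgroup of $\operatorname{Gal}(\bar K/K)$ is a
$\Q_2$-linear combination of divisor classes. This depends only on
$S_{\bar K}$.
\end{definition}

We rely on the following results.
\begin{itemize}
\item[\bf K1.] The Tate property holds if $p_g=0$. It holds for abelian
surfaces and products of curves \cite{faltings}, and for K3 surfaces
\cite{andreK3}. It descends along dominant rational maps
\cite[Theorem~5.2]{tate94}.

\item[\bf K2.] There is an algorithm that computes $\rho(S)$ for every
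surface $S$ over a number field that has the Tate property
\cite[Sections~7 and~8]{ptl}.

\item[\bf K3.] In a smooth projective family over a variety over $\Qb$,
the Picard number of each closed fibre is at least that of the geometric
generic fibre. Equality holds for some closed fibre (Andr\'e; see
\cite[Theorem~1.1]{mp}).

\item[\bf K4.] Let $S$ be a smooth projective surface with $K_S\equiv0$
over a field $F$ of characteristic zero. Then the ample cone is covered by
the $\Aut_F(S)$-translates of a rational polyhedral subcone of the nef
cone (Sterk, Namikawa and Kawamata; see
\cite[Theorem~2.1 and Remark~2.2]{kawamata}). Consequently, for each
ample divisor $H$ the cone
\[
\cD:=\{x\in N^1(S)_\R \mid x\text{ is nef and }x\cdot H\leq x\cdot g^*H
\text{ for all }g\in\Aut_F(S)\}
\]
is rational polyhedral
\cite[Proposition~4.1 and Application~4.14]{looijenga}. (Looijenga works
inside the convex hull of the rational nef classes. This gives the same
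cone, because $\cD$ contains $H$ and is therefore the closure of its
ample part.)
\end{itemize}

\section{Birational maps from polarizations}
\label{sec:maps}

Let $X$ be a smooth projective variety with plurigenus $P_m(X)>0$. Let
$Z\subset\PP^{P_m(X)-1}$ be the closure of the image of the map given by
$|mK_X|$, and put $F:=\Qb(Z)$.

\begin{definition}
An \emph{$m$-canonical fibre} of $X$ is a smooth projective variety $S$
over $F$ with $\dim S\leq2$ and $K_S\equiv0$, whose function field is
$F$-isomorphic to $\Qb(X)$.
\end{definition}

Birational maps between such varieties are isomorphisms, so $S$ is unique
if it exists. Its existence can be decided. Indeed, a curve or surface has
such a model if and only if its smooth models have $P_{12}=1$, and then we
find $S$ by search. As $S$ is not uniruled, the automorphisms of
$S_{\bar F}$ that preserve a given ample line bundle form a finite group.

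\begin{definition}
A \emph{polarization list} for $(S,d)$ consists of an integer $e\geq1$
and finitely many very ample line bundles $L_i$ on $S$ with the following
property. For every ample line bundle $L$ on $S$ of degree
$(L^{\dim S})=d$ there are $g\in\Aut_F(S)$ and $i$ such that
$g^*L^{\otimes e}\cong L_i$.
\end{definition}

We may always replace $e$ by a multiple, and the $L_i$ by the
corresponding powers.

\begin{lemma}
\label{lem:proj}
Let $Z,Z'\subset\PP^n$ be varieties over $\Qb$ with function fields $F$
and $F'$. Let $S\subset\PP^r_F$ and $S'\subset\PP^r_{F'}$ be smooth
varieties, and suppose that the stabilizer of $S$ in $\PGL_{r+1}(\bar F)$
is finite. Then we can decide whether there are $g\in\PGL_{n+1}(\Qb)$ and
$h\in\PGL_{r+1}(F)$ such that $g(Z)=Z'$ and $h(S)=g^*S'$.
\end{lemma}

\begin{proof}
Spread $S$ and $S'$ out to smooth families over dense open subsets of $Z$
and $Z'$, such that the fibres $S_z$ have finite stabilizers. Quantifier
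elimination describes the constructible set
\[
W:=\{(g,z,h)\mid g(Z)=Z',\ h(S_z)=S'_{g(z)}\}
\]
by explicit equations and inequations. For fixed $g$, the solutions
$h\in\PGL_{r+1}(F)$ are the rational sections of $W_g\to Z$. This map has
finite fibres, so the closure of such a section is an irreducible
component of the closure of $W_g$. By B\'ezout's theorem its degree is at
most a number that is independent of $g$ and computable from the
description of $W$.

Thus we ask for $g$ and for a closed set, cut out by equations of bounded
degree, whose fibre over a general $z\in Z$ is a single point of $W_g$.
Since dimension is definable, this is a first order sentence over $\Qb$.
\end{proof}

\begin{proposition}
\label{prp:maps}
Suppose that $P_m(X)=P_m(Y)>0$ and that $X$ and $Y$ have $m$-canonical
fibres $S$ and $S'$ of equal dimension. Let $L'$ be a very ample line
bundle of degree $d$ on $S'$. Given a polarization list for $(S,d)$, we
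can decide whether $X$ and $Y$ are birational.
\end{proposition}

\begin{proof}
A birational map identifies $H^0(X,mK_X)$ with $H^0(Y,mK_Y)$. It therefore
induces a projective isomorphism $g\colon Z\to Z'$ between the
$m$-canonical images, and an $F$-isomorphism $S\cong g^*S'$. Conversely,
such a pair gives a birational map.

The pullback of $L'$ to $S$ is ample of degree $d$. After composing with
an automorphism of $S$, we may assume that $L'^{\otimes e}$ pulls back to
some $L_i$. So it suffices to apply Lemma~\ref{lem:proj}, for each $i$
with $h^0(L_i)=h^0(L'^{\otimes e})$, to $S$ embedded by $|L_i|$ and $S'$
embedded by $|L'^{\otimes e}|$.
\end{proof}

\section{Reduction to the generic fibre}
\label{sec:base}

\begin{definition}
A smooth projective variety $S$ over a function field $F$ is a
\emph{base case} if one of the following holds:
\begin{itemize}
\item[\bf B1.] $S$ is a point.
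\item[\bf B2.] $S$ is a curve of genus one.
\item[\bf B3.] $S$ is a K3 surface or an Enriques surface.
\item[\bf B4.] $S$ is a bielliptic surface.
\item[\bf B5.] $S$ is an abelian surface and $F=\Qb$.
\end{itemize}
A variety $X$ over $\Qb$ is \emph{admissible} if $\dim X\leq2$, or if
$\kappa(X)\geq\dim X-2$ and the general fibre of its Iitaka fibration is
not birational to an abelian surface.
\end{definition}

If $\kappa(X)\geq0$ and $m$ is sufficiently divisible, then the generic
fibre of the $m$-canonical map is geometrically integral, of dimension
$\dim X-\kappa(X)$ and of Kodaira dimension zero. Hence an admissible $X$
with $\kappa(X)\geq0$ has an $m$-canonical fibre that is a base case.

We now state the theorems. Their proofs are postponed to
Section~\ref{sec:proofs}.

\begin{theorem}
\label{thm:main}
For every admissible variety $X$ and every variety $Y$ over $\Qb$,
Algorithm~\ref{alg} terminates and decides whether $X$ and $Y$ are
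birational.
\end{theorem}

\begin{theorem}
\label{thm:tate}
Every elliptic surface with a section over a number field has the Tate
property.
\end{theorem}

\section{Polarizations for the base cases}
\label{sec:pol}

In this section we use Theorem~\ref{thm:tate} to compute polarization
lists.

\begin{lemma}
\label{lem:picard}
Let $S$ be a smooth projective surface over a function field $F$ that is
elliptic with a section or has $K_S\equiv0$. Then we can compute divisors
that form bases of $N^1(S_{\bar F})_\Q$ and of $N^1(S)_\Q$.
\end{lemma}

\begin{proof}
Spread $S$ out to a smooth projective family over $\Qb$ whose closed
fibres are of the same kind. By K1, K2 and Theorem~\ref{thm:tate} we can
compute their Picard numbers one after another. In parallel we enumerate
curves on $S_{\bar F}$ and compute the ranks of their intersection
matrices. The first process gives upper bounds for $\rho(S)$ and the
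second gives lower bounds. By K3 they meet, and at that point we have a
basis of $N^1(S_{\bar F})_\Q$. The traces of its members span $N^1(S)_\Q$.
\end{proof}

\begin{proposition}
\label{prp:MW}
Given an elliptic curve $E$ over a function field $F$ and $d\geq1$, we can
compute representatives for the finite group $E(F)/dE(F)$.
\end{proposition}

\begin{proof}
Call $E$ constant if $E\cong E_0\times F$ with $E_0$ defined over $\Qb$.
This can be tested. Put $E(F)_0:=E_0(\Qb)$ in that case and $E(F)_0:=0$
otherwise. The group $E(F)_0$ is divisible, and $E(F)/E(F)_0$ is finitely
generated by the Lang--N\'eron theorem. Let $r$ be its rank.

We first compute a finite set $\Sigma\subset E(F)$ that spans
$(E(F)/E(F)_0)\otimes\Q$, by induction on the transcendence degree. For
$F=\Qb$ take $\Sigma=\emptyset$. In general we may replace $F$ by a finite
extension, because the traces of a spanning set form a spanning set. So
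let $F=F_1(C)$ for a smooth projective curve $C$ over a function field
$F_1$. We may assume that either $j(E)\notin F_1$, or $E$ is the base
change of a curve $E_1$ over $F_1$. In the first case put $E_1:=0$.

Apply Lemma~\ref{lem:picard} to the elliptic surface over $C$ with generic
fibre $E$, and enlarge $F_1$ so that the geometric basis is defined over
it. Restrict each basis divisor to $E$ and add up its points. By the
Shioda--Tate formula the resulting points span
$(E(F)/E_1(F_1))\otimes\Q$. We obtain $\Sigma$ by adjoining a spanning set
for $E_1(F_1)$.

The order of $E(F)/dE(F)$ is $d^rn_0$, where $n_0=1$ if $E$ is constant
and $n_0=|E(F)[d]|$ otherwise. A search for relations among the points of
$\Sigma$ modulo $E(F)_0$ gives upper bounds for $r$ that eventually equal
$r$. In parallel we search for points that are pairwise incongruent modulo
$dE(F)$; divisibility by $d$ is tested by factorization. We stop when the
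number of these points reaches the current upper bound for $d^rn_0$.
\end{proof}

\begin{proposition}
\label{prp:list}
Given a base case $S$ and $d\geq1$, we can compute a polarization list for
$(S,d)$.
\end{proposition}

\begin{proof}
Case B1 is trivial. In the other cases we first compute $e$ and finitely
many ample $L_i$ such that, for each ample $L$ of degree $d$, some
$g^*L^{\otimes e}\otimes L_i^{-1}$ lies in $\Pic^0_S(F)$. In case B2 we
take any ample $H$ and put $e:=\deg H$ and $L_1:=H^{\otimes d}$.

Suppose that $S$ is a surface. Fix an ample divisor $H$, and let
$\cP\subset N^1(S)_\R$ be the component of $\{x^2>0\}$ that contains $H$.
Lemma~\ref{lem:picard} gives coordinates on $N^1(S)_\Q$. The cone $\cD$ of
K4 is defined by the following inequalities, which we can enumerate:
\begin{align*}
x\cdot C&\geq0 &&\text{for integral curves $C\subset S$},\\
x\cdot v&\geq0 &&\text{for rational classes $v\in\overline{\cP}$},\\
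x\cdot(g^*H-H)&\geq0 &&\text{for $g\in\Aut_F(S)$ with $g^*H\not\equiv H$}.
\end{align*}
We claim that finitely many of them suffice. An integral curve with $C^2<0$
is a Galois orbit of $(-2)$-curves. Galois acts on $N^1(S_{\bar F})$
through a finite group, so $C^2$ is bounded. Moreover, $(g^*H)^2=H^2$.
Hence on a compact subset of $\cP$ all but finitely many of the distinct
inequalities are strict. It follows that $H$ is an interior point of
$\cD$, and that each facet of $\cD$ that meets $\cP$ is cut out by one
inequality. Any other facet is the origin or a rational isotropic ray, and
is cut out by an inequality of the second kind. This proves the claim.

We impose the inequalities one at a time until the cone they define lies
in $\overline{\cP}$. Let $v_1,\dots,v_s$ be non-zero divisor classes that
generate this cone. Each ample $L$ has a translate in $\cD$, obtained by
minimizing $L\cdot H$ over its orbit. Write this translate as
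$L=\sum a_jv_j$ with $a_j\geq0$. As $L\cdot v_j\geq1$, we have
$d=L^2\geq\sum a_j$, and so $L\cdot H\leq d\max_j(v_j\cdot H)$.

The class of $L$ lies in the dual of the lattice spanned by our basis. By
the Hodge index theorem we get a finite list of candidates. We multiply
them by the absolute value of the discriminant of that lattice to obtain
explicit divisors. We multiply further by $6$, which kills the torsion of
the N\'eron--Severi group. Among the resulting divisors we keep the ample
ones, which by Reider's theorem are those whose fourth multiple is very
ample. These are the $L_i$.

It remains to remove the ambiguity in $\Pic^0_S(F)$. In case B3 this group
is zero. In case B5 every line bundle algebraically equivalent to $L_i$ is
a translate of $L_i$.

In cases B2 and B4 the group $E:=\Aut^0_S$ is an elliptic curve. We find
it by searching for an elliptic curve that acts faithfully on $S$. The map
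\[
\phi\colon E\to\Pic^0_S,\qquad P\mapsto P^*L_i\otimes L_i^{-1}
\]
is an isogeny. Its kernel is killed by the number $n$ of projective
automorphisms of $S_{\bar F}$ embedded by a very ample power of $L_i$, and
$n$ is computable. So $\phi\circ\psi=n$ for an isogeny $\psi$ over $F$.
Compute representatives $P_j$ of $E(F)/nE(F)$ by
Proposition~\ref{prp:MW}. If $L=L_i\otimes J$ with $J\in\Pic^0_S(F)$, then
$\psi(J)=P_j+nP$ for some $j$ and some $P\in E(F)$. Thus
\[
L^{\otimes n}\cong P^*\bigl(L_i^{\otimes(n-1)}\otimes P_j^*L_i\bigr).
\]
Suitable powers of the bundles in parentheses, chosen to be very ample and
to correspond to a common exponent $e$, form the required list. In cases
B3 and B5 we take very ample powers of the $L_i$.
\end{proof}

\begin{algo}
\label{alg}
\ \\
{\bf Input.} An admissible variety $X$ and a variety $Y$ over $\Qb$.\\
{\bf Output.} Whether $X$ and $Y$ are birational.\\
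{\bf Method.}
\begin{enumerate}
\item If $\dim X\neq\dim Y$, return \emph{no}. Pass to smooth projective
models.
\item Suppose that $\dim X=2$ and $P_{12}(X)=0$. If $P_{12}(Y)\neq0$,
return \emph{no}. Otherwise search for birational maps
$X\dashrightarrow C\times\PP^1$ and $Y\dashrightarrow C'\times\PP^1$, and
replace $(X,Y)$ by the smooth projective curves $(C,C')$.
\item If $X$ is a curve of genus zero, return whether $Y$ has genus zero.
\item Search for $m$ such that $X$ has an $m$-canonical fibre $S$ that is
a base case.
\item If $P_m(Y)\neq P_m(X)$, or if $Y$ has no $m$-canonical fibre $S'$ of
dimension $\dim S$, return \emph{no}.
\item Choose a very ample line bundle on $S'$ and let $d$ be its degree.
Compute a polarization list for $(S,d)$ by Proposition~\ref{prp:list}, and
return the answer of Proposition~\ref{prp:maps}.
\end{enumerate}
\end{algo}

\section{Applications}
\label{sec:app}

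\begin{corollary}
The following problems are decidable.
\begin{itemize}
\item[\bf a)] Are two given function fields of transcendence degree two
isomorphic over $\Qb$?
\item[\bf b)] Are two given smooth projective surfaces over $\Qb$ with nef
canonical class isomorphic?
\item[\bf c)] Does a given curve of genus one over a function field have a
rational point?
\end{itemize}
\end{corollary}

\begin{proof}
Assertion a) restates Theorem~\ref{thm:main} for surfaces. It implies b),
since birational maps between such surfaces are isomorphisms. A curve as
in c) has a point if and only if it is isomorphic to its Jacobian. We
decide this as in Proposition~\ref{prp:maps}, with $g$ restricted to the
identity in the proof of Lemma~\ref{lem:proj}.
\end{proof}

\section{Proofs of the two theorems}
\label{sec:proofs}

We begin with Theorem~\ref{thm:tate}. Let $\cE\to C$ be an elliptic
surface with a section over a number field $K$, and let $E$ be its generic
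fibre. If $j(E)$ is constant, then $\cE$ is dominated by a product of
curves and K1 applies. So we assume that $j(E)$ is not constant. By K1 we
may replace $C$ by a finite cover and $K$ by a finite extension.

\paragraph{Coordinates.}
We may assume that $E$ is given by $y^2=x^3+a_4x+a_6$, where $a_4$ and
$a_6$ are regular at a point $o\in C(K)$ and the cubic over $o$ is nodal.
Put $\Delta:=4(4a_4^3+27a_6^2)$. Choose a non-constant $\tau\in K(C)$ whose
only zero is $o$, and which has a pole at every other point where $\Delta$
vanishes or $a_4$ or $a_6$ has a pole. Let $B\subset C$ be the complement
of the poles of $\tau$, and let $U:=B\setminus\{o\}$. We regard $E$ as an
elliptic curve over $U$. After scaling by an integer, $a_4$ and $a_6$ are
integral over $\Z[\tau]$.

\paragraph{The coverings.}
Let $\Lambda$ be the $2$-adic Tate module of $E$, viewed as a sheaf on $U$.
The kernel of the restriction from $H^2(\cE_{\bar K},\Q_2(1))$ to the part
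of $\cE$ over $U$ is spanned by components of fibres. By the Leray spectral
sequence, the target is the direct sum of $H^1(U_{\bar K},\Lambda_\Q)$ and
the line spanned by the zero section. Up to sign, the divisor $(P)-(O)$
corresponds to the Kummer class of the section $P$.

Suppose that Theorem~\ref{thm:tate} fails. After enlarging $K$, there is
then a Galois invariant $\alpha\in H^1(U_{\bar K},\Lambda_\Q)$ outside the
Kummer image of $E(\bar K(C))\otimes\Q_2$.

For a sufficiently divisible integer $D$, the curves $U$ and $E$ have
smooth models over $\cO_K[1/D]$; call the first one $\cU$. We may assume
that the higher direct images of $\Lambda_\Q$ on
$\operatorname{Spec}\cO_K[1/D]$ are lisse and commute with base change
\cite[Section~4.7]{katz}. The zeroth one vanishes, since $j(E)$ is not
constant. By the Leray spectral sequence $\alpha$ extends to $\cU$. After
passing to a multiple we have $\alpha\in H^1(\cU,\Lambda)$.

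From now on $N$ denotes a power of $2$. For $a\geq1$ let $T_{a,N}$ be the
$N$-covering with class $a\alpha\bmod N$ in $H^1(U,E[N])$. This is a torsor
$T$ under $E$ with a finite \'etale map $\nu\colon T\to E$ such that
$\nu(z+P)=\nu(z)+NP$. Over any field, a point of $E$ lifts to $T$ if and
only if its Kummer class is the class of $T$. By the Kummer sequence, the
torsors $T_{1,N}$ define a non-zero element of the Tate module of
$H^1(U_{\bar K},E)\subset H^1(\bar K(C),E)$. Hence
\begin{equation}
\label{eq:order}
\text{the order of $T_{1,N}$ in $H^1(\bar K(C),E)$ tends to infinity with
$N$.}
\end{equation}

\paragraph{The Tate curve.}
Let $q$ be the Tate parameter of $E$ at $o$, and let $r:=\ord_oq$. After
enlarging $K$ we define a formal parameter $t$ at $o$ by $q=(Dt)^r$, and
$E$ becomes the Tate curve over $K((t))$; see \cite[Chapter~V]{sil2} and
\cite[Section~8.8]{km}. We write $u\mapsto[u]$ for its uniformization. For
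some $\beta\in K[[t]]^*$ we have
\[
x([u])=\beta^2\Bigl(\frac1{12}+\sum_{i\in\Z}\frac{q^iu}{(1-q^iu)^2}
-2\sum_{i\geq1}\frac{q^i}{(1-q^i)^2}\Bigr).
\]
We set
\begin{gather*}
\theta(u):=(1-u)\prod_{i\geq1}(1-q^iu)(1-q^i/u),\\
R:=\cO_K[[t]],\qquad A:=R[1/(Dt)],\qquad \Gamma:=\cO_K[1/D]^*.
\end{gather*}
The parameter $q$ is a power series in $1/j(E)$ with integer coefficients,
and $\beta^4=-48a_4/E_4(q)$ with the Eisenstein series $E_4$. So under each
complex embedding, $t$ is an analytic coordinate at $o$ and $\beta$
converges. Moreover, by Eisenstein's theorem on algebraic power series, we
can choose $D$ so divisible that
\begin{itemize}
\item $\tau\in R$ and $\beta\in R[1/D]^*$,
\item expansion at $o$ defines a morphism $\operatorname{Spec}A\to\cU$,
\item $6\mid D$ and $\cO_K[1/D]$ is a principal ideal domain.
\end{itemize}
Then $E$ is the Tate curve over $A$. We have $\Pic A=0$ and
$A^*=\Gamma\times t^\Z\times(1+tR)$.

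Let $R'$ be $R[[w]]$ or a domain that is a finite extension of $R$, and let
$u\in R'[1/D]^*$. Then $q^iu^{\pm1}\in tR'$ for large $i$. So $[u]$ is a
point of $E(\Frac R')$, and it depends functorially and homomorphically on
$u$.

\begin{lemma}
\label{lem:point}
After replacing $D$ by $4D$ and $\alpha$ by $r\alpha$, the following holds.
For every $N$ there are $\gamma\in\Gamma\times(1+tR)$ and
$s\in T_{1,N}(\Frac R)$ with $\nu(s)=[\gamma]$.
\end{lemma}

\begin{proof}
Over $A$ there are compatible exact sequences
$0\to\mu_N\to E[N]\to\Z/N\to0$ with extension class $q$. Let
$\chi\in H^1(A,\Z_2)$ be the image of $\alpha$. We show that $\chi$ becomes
zero when $t$ is replaced by $t':=t/4$.

Over $K((t))$ the character $\chi$ is unramified, because $K$ contains only
finitely many roots of unity. It lifts to $\Lambda$, so $\chi\cup q=0$.
Taking the residue gives $r\chi=0$. Hence $\chi$ vanishes over $K((t))$.

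Let $v$ be a finite place of $K$, let $L:=K_v(\mu_N)$, and let $\varpi$ be
a uniformizer of $L$. Fix a compatible system of roots of unity. The ring
$\cO_L[[t]][1/(\varpi t)]$ is factorial, so over it $\chi\bmod N$ is the
Kummer class of a unit $f_N$. As $\chi$ vanishes over $L((t))$, we can take
$f_N\in1+t\cO_L[[t]]$. It is then unique up to $N$-th powers in this group.
We claim that
\[
f_N^{1/N}\in\cO_L[[t']].
\]
This is clear if $v\nmid2$. Suppose that $v\mid2$, and put
$\ell_N:=f_N^{-1}\,df_N/dt$. Let $\varepsilon$ be the cyclotomic character.
Since $\chi$ is defined over $K_v$, we have
\[
\ell_{2N}\equiv\ell_N
\quad\text{and}\quad
\sigma(\ell_N)\equiv\varepsilon(\sigma)\,\ell_N \pmod N
\qquad\text{for }\sigma\in\operatorname{Gal}(\bar K_v/K_v).
\]
So the $\ell_N$ converge to a series $\ell\in\cO_{\CC_2}[[t]]$ with
$\sigma(\ell)=\varepsilon(\sigma)\ell$. By Tate's theorem
$H^0(K_v,\CC_2(-1))=0$ \cite[Section~3.3]{tate67}, and thus $\ell=0$.
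Therefore $\ell_N\equiv0\pmod N$, which means that
\[
N^{-1}\log f_N=\sum_{i\geq1}b_i\,\frac{4^i}{i}\,t'^i
\qquad\text{with }b_i\in\cO_L .
\]
All coefficients on the right are divisible by $4$. So the exponential of
this series is integral, and the claim follows.

The cyclic cover of $\operatorname{Spec}A$ defined by $\chi\bmod N$ has a
$K((t))$-point. After multiplication by a power of $Dt$, the coordinates of
this point are integral over $R$. By the claim they lie in
$\Frac\cO_L[[t']]$, and hence in $\cO_L[[t']]$. As this holds for all $v$,
they lie in $\cO_K[[t']]$. Thus $\chi=0$ once $D$ is replaced by $4D$.

Now $\alpha\bmod N$ comes from $H^1(A,\mu_N)=A^*/A^{*N}$. The element
$q=D^rt^r$ maps to zero in $H^1(A,E[N])$. So $r\alpha\bmod N$ comes from
some $\gamma\in\Gamma\times(1+tR)$. Since $N[\gamma^{1/N}]=[\gamma]$, the
image of $\gamma$ over $\Frac R$ is the Kummer class of $[\gamma]$.
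\end{proof}

\paragraph{Analytic data.}
We make the following choices for each embedding $K\to\CC$. Write
$\tau=\tau_lt^l+\cdots$ with $\tau_l\neq0$, and let
\[
\Omega:=\{p\in B(\CC)\mid |\tau(p)|\leq2^l|\tau_l|\}.
\]
This set is compact and its boundary lies in $U(\CC)$. Let
$f=f_it^i+\cdots$ be holomorphic on $B(\CC)$. The maximum principle for
$f^l/\tau^i$ gives
\begin{equation}
\label{eq:schwarz}
|f_i|\leq2^{-i}\max_{\partial\Omega}|f|.
\end{equation}

The surface $B(\CC)$ is the interior of a disc with finitely many bands
attached. Hence $B(\CC)=V_0\cup V_1$, where $V_0$ is an open topological
disc, $V_1$ and $V_0\cap V_1$ are finite disjoint unions of such discs, and
$o\notin V_1$. Since $B(\CC)$ is Stein, each holomorphic function $f$ on
$V_0\cap V_1$ can be written as $f=f^{(0)}-f^{(1)}$ with $f^{(j)}$
holomorphic on $V_j$. We fix such a decomposition that is $\CC$-linear in
$f$.

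Let $\wp$ and $\sigma$ be the Weierstrass functions of the fibres, and let
$\Exp(\zeta):=(\wp(\zeta),\wp'(\zeta)/2)$. Both $\sigma^2$ and
$\sigma^2\wp$ are entire in $(\zeta,a_4,a_6)$. For a period $\omega$ with
quasi-period $\eta(\omega)$ we have
\begin{equation}
\label{eq:sigma}
\sigma(\zeta+\omega)^2=\sigma(\zeta)^2
\exp\bigl(\eta(\omega)(2\zeta+\omega)\bigr).
\end{equation}
Near $o$ there are holomorphic functions $p_0,p_1,p_2$ of $t$ such that
\cite[Section~I.6]{sil2}
\begin{equation}
\label{eq:compare}
\Exp(\zeta)=[\exp(\beta\zeta)],\qquad
\sigma(\zeta)^2=\theta(\exp(\beta\zeta))^2\exp(p_0+p_1\zeta+p_2\zeta^2).
\end{equation}
Fix a basis $\lambda_1,\dots,\lambda_h$ for the sections of the period
lattice over $V_0\cap V_1$, and extend $\eta$ linearly to their rational
span.

\medskip
\emph{From here on, the constants implied by $O(\cdot)$ depend only on the
data fixed so far.} In particular, they do not depend on $N$, on the
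covering, or on the integers $M$ and $m$ below.

\begin{definition}
Let $M\geq1$. A covering $T=T_{a,N}$ is \emph{$M$-good} if there are
$\gamma\in\Gamma\times(1+tR)$ and $s\in T(\Frac R)$ with
\[
\nu(s)=[\gamma]\quad\text{and}\quad D^N\gamma^{\pm1}\in R,
\]
and if for each embedding $K\to\CC$ there are
\begin{itemize}
\item holomorphic sections $Q_j$ of $\nu^{-1}(O)$ over $V_j\setminus\{o\}$
with $Q_1-Q_0=\Exp(\lambda)$, where $\lambda=\sum c_i\lambda_i$ and
$c_i\in N^{-1}\Z\cap[-1,1]$,
\item a series $g\in\CC[[t]]$ with $g^N=\gamma$ and $s=Q_0+[g]$,
\item a holomorphic function $\xi_0$ on $B(\CC)$ with $|\xi_0|\leq1$ on
$\Omega$ and
\begin{equation}
\label{eq:jet}
g\equiv\exp\bigl(\beta(\lambda^{(0)}+\xi_0)\bigr)\pmod{t^{M+1}}.
\end{equation}
\end{itemize}
\end{definition}

\begin{lemma}
\label{lem:good}
For every $M$ there is an $M$-good covering that has no closed point of
degree less than $M$ over $\bar K(C)$.
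\end{lemma}

\begin{proof}
We show that there is $a_0$, depending on $M$ but not on $N$, such that
$T_{a,N}$ is $M$-good for some $a\leq a_0$. The lemma then follows from
\eqref{eq:order}, since the order of a torsor divides the degree of each of
its closed points.

Take $\gamma$ and $s$ for $T_{1,N}$ from Lemma~\ref{lem:point}. For each
embedding choose $g$ with $g^N=\gamma$. Then $Q_0:=s-[g]$ is a
$\CC((t))$-point of the finite \'etale cover $\nu^{-1}(O)\to U$, so it
converges near $o$. It extends to $V_0\setminus\{o\}$, whose fundamental
group is generated by a small loop. Choose any section $Q_1$ over $V_1$,
and choose $c_i\in N^{-1}\Z$ with $Q_1-Q_0=\Exp(\sum c_i\lambda_i)$.

Write $z\mapsto az$ for the natural map $T_{1,N}\to T_{a,N}$. For
$u\in\Gamma\times(1+tR)$ and integers $n_i$, the data
\[
s'=as-[u],\quad \gamma'=\gamma^au^{-N},\quad g'=g^au^{-1},\quad
Q_j'=aQ_j,\quad c_i'=ac_i-n_i
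\]
satisfy the same identities on $T_{a,N}$. Consider the abelian Lie group
\[
(\Gamma\otimes\R)\times\bigl(1+t\,K_\R[t]/(t^{M+1})\bigr)
\times\prod_{K\to\CC}(S^1\times\R^h),
\qquad\text{where }K_\R:=K\otimes\R .
\]
The elements $\bigl(u(0),\,u/u(0),\,(u(0)/|u(0)|,\,n_i)\bigr)$ form a
discrete cocompact subgroup. Our data define the element
\[
\bigl(\gamma(0)\otimes N^{-1},\ (\gamma/\gamma(0))^{1/N},\
(g(0)/|g(0)|,\,c_i)\bigr).
\]
By the box principle, for each neighbourhood of the identity in the compact
quotient there is $a_0$ such that every element has a multiple in this
neighbourhood with multiplier $1\leq a\leq a_0$. Hence for each $\delta>0$
we find $a\leq a_0(M,\delta)$, $u$ and $n_i$ such that
\begin{itemize}
\item $|\ord_v\gamma'(0)|\leq N$ for all finite places $v$, and
$|c_i'|\leq\delta$;
\item for each embedding, the coefficients of $1,t,\dots,t^M$ in $\log g'$
have absolute value at most $\delta$.
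\end{itemize}
For the constant term we have used that $|g'(0)|=|\gamma'(0)|^{1/N}$. It
follows that $D^N\gamma'^{\pm1}\in R$. It also follows that the $M$-jet of
$\beta^{-1}\log g'-\sum c_i'\lambda_i^{(0)}$ tends to zero with $\delta$,
uniformly in $N$. Every $M$-jet at $o$ is the jet of a holomorphic function
on $B(\CC)$, which we can choose to depend linearly on the jet. So $\xi_0$
exists if $\delta$ is small enough in terms of $M$.
\end{proof}

Next we construct auxiliary functions. A \emph{valued point} of a covering
$T$ is a point $z\in T(L)$ with $\nu(z)\neq O$, where $L\supset K$ is $\CC$
or a field with a non-archimedean absolute value. We put
$H(z):=2\max(1,|\tau(z)|)$ in the first case and $H(z):=\max(1,|\tau(z)|)$
in the second. For $m\geq1$ we always write $k:=mN^2$. A regular function
$\varphi$ on the $K$-scheme $T\setminus\nu^{-1}(O)$ is \emph{$m$-small} if
\begin{equation}
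\label{eq:small}
|\varphi(z)|\leq H(z)^{C_0k}\max(1,|x(\nu z)|)^m
\quad\text{for all valued points $z$,}
\end{equation}
where $C_0$ is the constant of the following lemma.

\begin{lemma}
\label{lem:many}
There is a constant $C_0$ with the following property. For every covering
$T=T_{a,N}$ and all sufficiently large $m$, there is a set $\cS$ of at least
$2^{k^3}$ functions on $T$ whose differences are all $m$-small.
\end{lemma}

\begin{proof}
Duplication acts on the $x$-coordinate by the quartic forms
\[
X^4-2a_4X^2Z^2-8a_6XZ^3+a_4^2Z^4
\quad\text{and}\quad
4Z(X^3+a_4XZ^2+a_6Z^3).
\]
The ideal they generate in $\Z[a_4,a_6,X,Z]$ contains $\Delta X^7$ and
$\Delta Z^7$ \cite[Sublemma~VIII.4.3]{sil1}. Iteration gives forms $X_N$
and $Z_N$ of degree $N^2$ that describe multiplication by $N$. Since $a_4$
and $a_6$ are integral over $\Z[\tau]$, we have
$|a_4|,|a_6|,|\Delta|\leq H^{O(1)}$. Induction gives
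\[
\max(|X_N|,|Z_N|)\geq\bigl(|\Delta|H^{-O(1)}\bigr)^{(N^2-1)/3}
\geq|\Delta|^{N^2}H^{-O(N^2)}
\qquad\text{if }\max(|X|,|Z|)=1 .
\]

Let $U'\to U$ be a connected finite \'etale Galois cover, of degree $n$,
over which $\nu^{-1}(O)$ has a section $Q$. Consider the polynomials
$f\in\Z[\tau,X,Z]$ that have degree at most $k$ in $\tau$, are homogeneous
of degree $k$ in $X$ and $Z$, and have coefficients in $[0,2^k)$. There are
at least $2^{k^3}$ of them. On $T\times_UU'$ define
\[
\psi_f(z):=\frac{\Delta^kf(\tau,X,Z)}{Z_N(X,Z)^m},
\qquad\text{where }(X:Z)=x(z-Q).
\]
As $N(z-Q)=\nu z$, this function is regular outside $\nu^{-1}(O)$, and
\[
|\psi_f(z)|\leq H(z)^{O(k)}\max(1,|x(\nu z)|)^m .
\]

We now descend to $T$. Let $b_1,\dots,b_n$ be a basis of the function field
of $U'$ over $K(C)$, with dual basis $b_i^*$ for the trace form. Choose a
non-zero $\vartheta\in\Z[\tau]$ such that all $\vartheta b_i^*b_j$ are
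integral over $\Z[\tau]$. To a tuple $(f_1,\dots,f_n)$ we assign the
functions
\[
\varphi_i:=\Tr\Bigl(\sum_j\vartheta b_i^*b_j\psi_{f_j}\Bigr),
\qquad 1\leq i\leq n .
\]
We have $\sum b_i\varphi_i=\vartheta\sum b_j\psi_{f_j}$, so distinct tuples
$(f_j)$ give distinct tuples $(\varphi_i)$. The set $\cS$ of all
$\varphi_i$ that occur therefore satisfies $|\cS|^n\geq2^{nk^3}$.

Passing from the $\psi_f$ to differences of elements of $\cS$ costs a
factor $H^c$, where $c$ depends on $T$ but not on $m$. For large $m$ this
factor is at most $H^k$.
\end{proof}

Let $T$ be $M$-good. To an $m$-small function $\varphi$ we assign
\[
\Phi:=\varphi(s+[1+w])\;\theta\bigl(\gamma(1+w)^N\bigr)^{2m}
\in\Frac R[[w]].
\]
The point $s+[1+w]$ is generic on $T$, so $\Phi\neq0$ if $\varphi\neq0$. We
give $t^iw^j$ the \emph{weight} $i+Mj$. The \emph{weighted order} of a
non-zero series is the least weight of its monomials.

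\begin{lemma}
\label{lem:coeff}
Suppose that $T$ is $M$-good and that $\varphi\neq0$ is $m$-small.
\begin{itemize}
\item[\bf a)] We have $D^{C_1k}\Phi\in\cO_K[[t,w]]$ for a fixed integer
$C_1$.
\item[\bf b)] Let $t^iw^j$ be a monomial of least weight in $\Phi$. Then
each complex conjugate of its coefficient has absolute value at most
$2^{-i}\exp(O(k+j))$.
\end{itemize}
\end{lemma}

\begin{proof}
a) Put $u:=\gamma(1+w)^N$, so that $\nu(s+[1+w])=[u]$. We have
$D^Nu^{\pm1}\in R[[w]]$, and hence $q^iu^{\pm1}\in R[[w]]$ for $i\geq N$.
The defining formulas show that $\theta(u)^2$ and $\theta(u)^2x([u])$ lie in
$D^{-O(N^2)}R[[w]]$. Apply \eqref{eq:small} to $s+[1+w]$ with the absolute
value of a height one prime of $R[[w]]$. Here $H=1$, so
$|\Phi|\leq|D|^{-O(k)}$. The assertion follows because $R[[w]]$ is normal.

b) Fix an embedding and let $\xi$ be a complex variable. Put
$f:=\eta(\lambda)(\lambda^{(0)}+\lambda^{(1)})$. On $V_e\times\CC$, for
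$e=0,1$, we define $\zeta_e:=\lambda^{(e)}+\xi_0+\xi$ and
\[
z:=Q_e+\Exp(\zeta_e),\qquad
G:=\sigma(N\zeta_e)^2
\exp\Bigl(-N^2\bigl(f^{(e)}+2\eta(\lambda)^{(e)}(\xi_0+\xi)\bigr)\Bigr).
\]
On the overlap $\zeta_0-\zeta_1=\lambda$, and $N\lambda$ is a period. So
$z$ is a well defined map $U(\CC)\times\CC\to T(\CC)$ with
$\nu z=\Exp(N\zeta_e)$. By \eqref{eq:sigma}, $G$ is a well defined
holomorphic function on $B(\CC)\times\CC$.

By \eqref{eq:small} the function $\Psi:=\varphi(z)G^m$ satisfies
\[
|\Psi|\leq H^{C_0k}\bigl(|G|\max(1,|\wp(N\zeta_e)|)\bigr)^m .
\]
The right side is locally bounded, so $\Psi$ extends holomorphically to
$B(\CC)\times\CC$. Over the compact set $\partial\Omega\subset U(\CC)$,
equation \eqref{eq:sigma} gives
\[
|\sigma(\zeta)|^2\max(1,|\wp(\zeta)|)\leq\exp(O(1+|\zeta|^2)).
\]
Since $|c_i|\leq1$, the functions $\lambda^{(e)}$, $\eta(\lambda)^{(e)}$ and
$f^{(e)}$ range over bounded subsets of fixed finite-dimensional spaces.
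Cover $\partial\Omega$ by a compact subset of $V_0$ and a compact subset of
$V_1$. We obtain
\begin{equation}
\label{eq:Psi}
|\Psi|\leq\exp(O(k))\quad\text{on }\partial\Omega\times\{|\xi|\leq1\}.
\end{equation}

Now substitute $1+w=\exp(\beta\zeta_0)/g\in\CC[[t,\xi]]$, and give $\xi$ the
weight $M$. By \eqref{eq:jet}, $w$ equals $\beta(0)\xi$ plus terms of weight
greater than $M$. By \eqref{eq:compare} we have
\[
z=Q_0+[g(1+w)]=s+[1+w]
\quad\text{and}\quad
\exp(\beta N\zeta_0)=\gamma(1+w)^N .
\]
Using \eqref{eq:compare} once more, we see that $\Psi$ is the product of
$\Phi(t,w)$ and a unit, whose constant term $\epsilon$ satisfies
$\bigl|\log|\epsilon|\bigr|=O(k)$.

Let $b$ be the coefficient in the statement. Then the coefficient of $\xi^j$
in $\Psi$ is a holomorphic function on $B(\CC)$ whose expansion at $o$
begins with $\epsilon\,\beta(0)^jb\,t^i$. By \eqref{eq:Psi} and Cauchy's
estimate, this function is at most $\exp(O(k))$ on $\partial\Omega$. The
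assertion follows from \eqref{eq:schwarz}.
\end{proof}

\begin{lemma}
\label{lem:zero}
Suppose that $T$ is $M$-good and has no closed point of degree less than $M$
over $\bar K(C)$. If $\varphi\neq0$ is $m$-small, then the weighted order
$W$ of $\Phi$ is $O(k\sqrt M)$.
\end{lemma}

\begin{proof}
Let $\bar F$ be an algebraic closure of $\bar K(C)$. For each
$v\in C(\bar K)$ embed $\bar F$ into a complete algebraically closed field
$L_v$ whose absolute value extends $\exp(-\ord_v)$. We take
$L_o\supset K((t))$. On $E(L_v)$ let
$\mu_v(P):=\frac12\log\max(1,|x(P)|_v)$, and let $\hl_v$ be the N\'eron
local height \cite[Chapter~VI]{sil2}. We fix numbers $e_v\geq0$, almost all
zero, that bound each of
\[
|\hl_v-\mu_v|,\qquad\log|\tau|_v,\qquad\log|a_4|_v,\qquad\log|a_6|_v .
\]
The canonical height $\hh$ is a non-negative quadratic form on $E(\bar F)$.
For $P\neq O$ it is the average of $\sum_v\hl_v$ over the conjugates of $P$.

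By \eqref{eq:small}, the poles of $\varphi$ on the generic fibre of $T$ have
order at most $2m$. So its divisor there is
$\sum_{i=1}^{2k}(z_i)-2m\,\nu^*(O)$ with $z_i\in T(\bar F)$. By the
additivity and functoriality of N\'eron functions
\cite[Chapter~11, Section~1]{lang}, there are constants $d_v$, almost all
zero, such that
\begin{equation}
\label{eq:neron}
-\log|\varphi(z)|_v+2m\,\hl_v(\nu z)=\sum_i\hl_v(z-z_i)+d_v
\end{equation}
for all $z\in T(L_v)$ at which the terms are defined.

\emph{The heights of the zeros.}
By \eqref{eq:small} the left side of \eqref{eq:neron} is at least
$-O(k)\,e_v$. The points with $\mu_v(P)>e_v$ lie in the kernel of reduction
of an integral Weierstrass model, which has infinite index in $E(L_v)$. So
we can choose $z$ with $\mu_v(z-z_i)\leq e_v$ for all $i$. This shows that
$d_v\geq-O(k)\,e_v$.

Next choose $z\in T(\bar F)$, different from all $z_i$, such that $\nu z$ is
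a non-zero torsion point. Put $h_i:=\hh(z-z_i)=\hh(\nu z_i)/N^2$. Sum
\eqref{eq:neron} over $v$ and average over the conjugates of $z$. The
product formula gives $0=\sum_ih_i+\sum_vd_v$. Therefore
\begin{equation}
\label{eq:heights}
\sum_ih_i=O(k)\quad\text{and}\quad d_o=O(k).
\end{equation}

\emph{The zeros near $s$.}
For $b\in K$ let $s_b:=s+[1+bt^M]\in T(K((t)))$. The Weierstrass equation is
integral at $o$, so
\[
\mu_o(P-P')\geq\min(\mu_o(P),\mu_o(P')),
\qquad\text{where }\mu_o(O):=\infty.
\]
For $u\in K[[t]]^*$ we have $\mu_o([u])=\ord_t(1-u)=\ord_t\theta(u)$. In
particular $\mu_o(s_b-s_{b'})=M$ if $b\neq b'$. Hence for each $i$ there is
at most one $b$ with $\mu_o(s_b-z_i)>M$.

By avoiding finitely many values, we find $b$ such that $\nu(s_b)\neq O$,
$\ord_t\Phi(t,bt^M)=W$, and all the numbers $m_i:=\mu_o(s_b-z_i)$ lie in
$[0,M]$. Then \eqref{eq:neron} and \eqref{eq:heights} give
\begin{equation}
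\label{eq:W}
W=-\log|\varphi(s_b)|_o+2m\,\mu_o(\nu s_b)\leq\sum_im_i+O(k).
\end{equation}

\emph{Summing over pairs.}
The list of the $z_i$ splits into Galois orbits over $\bar K(C)$, possibly
with repetitions. Let $z_1,\dots,z_n$ be one orbit, so that $n\geq M$ by
hypothesis. The numbers $h_1,\dots,h_n$ are equal, and
$\hh(z_i-z_j)\leq4h_1$. The set of pairs $(z_i,z_j)$ with $i\neq j$ is
Galois stable. With $c:=\sum_ve_v$ we get
\[
4h_1n^2\geq\sum_{i\neq j}\hh(z_i-z_j)
=\sum_v\sum_{i\neq j}\hl_v(z_i-z_j)
\geq\sum_{i\neq j}\min(m_i,m_j)-cn^2 .
\]
Since $m_im_j\leq M\min(m_i,m_j)$ and $M\leq n$, it follows that
\[
\Bigl(\sum_{i=1}^nm_i\Bigr)^2\leq Mn^2(4h_1+c)+nM^2\leq Mn^2(4h_1+c+1).
\]
Thus $\sum_{i=1}^nm_i\leq\sqrt M\sum_{i=1}^n(4h_i+c+1)$. We add these
inequalities over all orbits and apply \eqref{eq:heights} and \eqref{eq:W}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tate}]
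Suppose that the theorem fails, and let the notation be as above. Given $M$,
take $T$ from Lemma~\ref{lem:good}. For large $m$ take $\cS$ from
Lemma~\ref{lem:many}, translated so that $0\in\cS$. By
Lemma~\ref{lem:coeff}a, each $\varphi\in\cS$ gives a series $D^{C_1k}\Phi$
with coefficients in $\cO_K$. Apply Lemma~\ref{lem:zero} to differences. It
shows that $\varphi$ is determined by the coefficients of weight at most
$W_0$, where $W_0=O(k\sqrt M)$.

Arrange the monomials $t^iw^j$ of weight at most $W_0$ by non-decreasing
weight. They all have $j\leq W_0/M=O(k/\sqrt M)$. Suppose that two of our
series agree in all monomials before $t^iw^j$. By Lemma~\ref{lem:coeff}b,
their coefficients of $t^iw^j$ differ by an algebraic integer whose
conjugates are all at most $2^{-i}\exp(O(k))$. So there is a constant $C_2$
such that this difference is zero for $i>C_2k$. For $i\leq C_2k$ it takes at
most $\exp(O(k))$ values.

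There are $O\bigl(k\,(k/\sqrt M+1)\bigr)$ monomials in our list with
$i\leq C_2k$. Consequently
\[
k^3\log2\leq\log|\cS|=O\bigl(k^3/\sqrt M+k^2\bigr).
\]
Letting $m$ tend to infinity gives $\log2=O(1/\sqrt M)$. The implied
constant does not depend on $M$, so we have a contradiction for large $M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By the theorem of Enriques, a smooth projective surface has $P_{12}=0$ if
and only if it is birational to a product $C\times\PP^1$. Two such products
are birational if and only if the curves are isomorphic. So steps 1--3 of
Algorithm~\ref{alg} terminate and are correct.

After these steps $X$ is admissible and $\kappa(X)\geq0$. Hence the search
in step~4 succeeds, as noted in Section~\ref{sec:base}. Step~5 compares
birational invariants. Step~6 terminates by Proposition~\ref{prp:list}, and
its answer is correct by Proposition~\ref{prp:maps}.
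\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{andreG} Y. Andr\'e, \emph{$G$-functions and geometry}, Vieweg, 1989.

\bibitem{andreK3} Y. Andr\'e, On the Shafarevich and Tate conjectures for
hyperk\"ahler varieties, \emph{Math. Ann.} 305 (1996).

\bibitem{asd} M. Artin and H. P. F. Swinnerton-Dyer, The Shafarevich--Tate
conjecture for pencils of elliptic curves on K3 surfaces, \emph{Invent.
Math.} 20 (1973).

\bibitem{bggp} M. Baker, E. Gonz\'alez-Jim\'enez, J. Gonz\'alez and
B. Poonen, Finiteness results for modular curves of genus at least 2,
\emph{Amer. J. Math.} 127 (2005).

\bibitem{bost} J.-B. Bost, Algebraic leaves of algebraic foliations over
number fields, \emph{Publ. Math. IH\'ES} 93 (2001).

\bibitem{bc} J.-B. Bost and F. Charles, Quasi-projective and formal-analytic
arithmetic surfaces, arXiv:2206.14242.

\bibitem{faltings} G. Faltings, Endlichkeitss\"atze f\"ur abelsche
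Variet\"aten \"uber Zahlk\"orpern, \emph{Invent. Math.} 73 (1983).

\bibitem{hs} M. Hindry and J. H. Silverman, The canonical height and
integral points on elliptic curves, \emph{Invent. Math.} 93 (1988).

\bibitem{katz} N. M. Katz, \emph{Sommes exponentielles}, Ast\'erisque 79,
1980.

\bibitem{km} N. M. Katz and B. Mazur, \emph{Arithmetic moduli of elliptic
curves}, Princeton University Press, 1985.

\bibitem{kawamata} Y. Kawamata, On the cone of divisors of Calabi--Yau fiber
spaces, \emph{Internat. J. Math.} 8 (1997).

\bibitem{lang} S. Lang, \emph{Fundamentals of Diophantine geometry},
Springer, 1983.

\bibitem{looijenga} E. Looijenga, Discrete automorphism groups of convex
cones of finite type, \emph{Compos. Math.} 150 (2014).

\bibitem{mp} D. Maulik and B. Poonen, N\'eron--Severi groups under
specialization, \emph{Duke Math. J.} 161 (2012).

\bibitem{poonen} B. Poonen, Undecidable problems: a sampler, in
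\emph{Interpreting G\"odel}, Cambridge University Press, 2014;
arXiv:1204.0299.

\bibitem{ptl} B. Poonen, D. Testa and R. van Luijk, Computing
N\'eron--Severi groups and cycle class groups, \emph{Compos. Math.} 151
(2015).

\bibitem{sil1} J. H. Silverman, \emph{The arithmetic of elliptic curves},
second edition, Springer, 2009.

\bibitem{sil2} J. H. Silverman, \emph{Advanced topics in the arithmetic of
elliptic curves}, Springer, 1994.

\bibitem{tate67} J. Tate, $p$-divisible groups, in \emph{Proceedings of a
conference on local fields}, Springer, 1967.

\bibitem{tate94} J. Tate, Conjectures on algebraic cycles in $\ell$-adic
cohomology, in \emph{Motives}, Proc. Sympos. Pure Math. 55, Part~1, 1994.

\bibitem{truong} T. T. Truong, Bounded birationality and isomorphism
problems are computable, arXiv:1801.00901.

\bibitem{yasuda} T. Yasuda, The isomorphism problem of projective schemes
and related algorithmic problems, arXiv:2107.09277.

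\end{thebibliography}
\end{document}
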